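\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Geo}{\operatorname{Geo}}
\newcommand{\Hom}{\operatorname{Hom}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Ground states and anyons]{Commuting Hamiltonians in the plane\\ Ground states and anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A ground state of an infinite quantum spin system is a state whose energy cannot be lowered by a local operation. The condition allows kinks, interfaces and isolated charges, and the full list of ground states is known for few models. For chains there are the results of Araki and Matsui, \cite{AM}, and of Koma and Nachtergaele, \cite{KN}. In two dimensions Cha, Naaijkens and Nachtergaele found all ground states of Kitaev's quantum double model, \cite{Ki}, for a finite abelian group. There is one sector of ground states for each type of anyon, \cite{CNN}. The non-abelian case was left open.

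Much has been learned since then. Charged ground states of the non-abelian models were constructed by Hamdan, \cite{Hm}. The representations which satisfy the superselection criterion were classified by Bols and Vadnerkar for quantum doubles, \cite{BoV}, and by Bols and Kj\ae r, \cite{BoK}, for the string-net models of Levin and Wen, \cite{LW}. The KMS states of the abelian models were found with groupoid methods in \cite{PP}. But an arbitrary ground state could a priori contain infinitely many excitations and violate the superselection criterion, and to our knowledge the set of all ground states has not been determined for either the non-abelian quantum doubles or the general string-net models.

We solve this problem for every commuting Hamiltonian in the plane which has local topological order. The class contains both families of models, and neither translation invariance nor algebraic input such as a group or a fusion category is assumed. The answer is Theorem \ref{main}. There are only finitely many irreducible representations of finite energy, and the ground states are exactly the density operators on the lowest eigenspaces of the Hamiltonian in these representations. In particular, all ground states are of type $I$.

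The theorem also answers, for this class, the question whether a two-dimensional system has only finitely many types of anyons, all of them mobile. This is generally expected. Apart from the models just mentioned it is known for translation invariant Pauli stabiliser codes, by work of Bomb\'in, \cite{Bo}, and Haah, \cite{Ha1}, and in a finite volume formulation under the exact entropy axioms of Shi, Kato and Kim, \cite{SKK}. In Section \ref{anyons} we bound the number of superselection sectors in terms of the local data of the Hamiltonian. Under translation invariance we show that every finite cluster of excitations can be moved by local unitaries, and that the superselection sectors are the same as the sectors of ground states.

The method comes from Thomsen's work on generalised gauge actions on graph $C^*$-algebras, \cite{Th1}. He showed that the ground states on a corner given by a vertex are the states carried by the geodesics of the graph, and that the factor type associated with an exit depends on how many parallel edges the exit has. See \cite{Th2} and \cite{LLN} for later developments. In Section \ref{graph} we cut the plane along concentric squares and thereby write any commuting Hamiltonian as such an action. The cutting is the decomposition of Bravyi and Vyalyi, \cite{BV}, and the resulting flow is an AF flow in the sense of \cite{BK}.

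It remains then to find the geodesics. In Section \ref{energy} we show that their total energy is bounded. Here we discard a few terms of the Hamiltonian in order to separate the others, a device used by Hastings in \cite{Hs}. In Section \ref{exits} we show that the paths of finite energy eventually follow finitely many exits, with no choice of edges left. This uses the entropy argument of Bravyi, Poulin and Terhal, \cite{BPT}; see also \cite{Ha2}.

\section{Preparations}

Each site of $\mathbb Z^2$ carries a Hilbert space of dimension at least $2$ and at most $d$. For a finite set $\Lambda$ of sites, $\mathcal H_\Lambda$ is the tensor product of these spaces and $\A_\Lambda$ is the algebra of operators on $\mathcal H_\Lambda$. Elements of such algebras are \emph{local}, and they are dense in a UHF algebra $\A$. For infinite $\Lambda$ we let $\A_\Lambda\subseteq\A$ be generated by the local elements supported in $\Lambda$. Distances are measured in the supremum norm, and $\Lambda^s$ is the set of sites within distance $s$ of $\Lambda$. A \emph{rectangle} is a product of two finite non-empty intervals of integers, and a \emph{plaquette} is a rectangle $\{i,i+1\}\times\{j,j+1\}$.

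The Hamiltonian is given by self-adjoint elements $h_p\in\A_p$, one for each plaquette $p$. For finite $\Lambda$, let $P_\Lambda$ be the projection onto the common kernel of the $h_p$ with $p\subseteq\Lambda$. The following three conditions are in force throughout.
\begin{enumerate}
\item[a)] The $h_p$ commute with each other.
\item[b)] For some $J\geq 1$, their spectra lie in a common finite subset of $\{0\}\cup[1,J]$.
\item[c)] $P_\Lambda\neq 0$ for all finite $\Lambda$, and there is an integer $s\geq 1$ such that
$$
P_{R^s}\A_RP_{R^s}=\mathbb CP_{R^s}
$$
for every rectangle $R$.
\end{enumerate}
Condition c) is \emph{local topological order}. It originates in \cite{BHM}, and in this form it is the first axiom, (LTO1), of \cite{JNPW}. The other axioms of \cite{JNPW} will not be needed. The restriction to plaquettes is harmless. Given commuting projections of bounded range, boundedly many at each site, one merges large square blocks into single sites, assigns each term to a plaquette containing its support, and lets $h_p$ be the sum of the terms assigned to $p$. If the original model satisfies (LTO1), the new one satisfies c) with $s=2$.

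By compactness there is a state $\omega_0$ with $\omega_0(h_p)=0$ for all $p$. It follows from c) that
\begin{equation}\label{lto}
P_{R^s}bP_{R^s}=\omega_0(b)P_{R^s},\qquad b\in\A_R .
\end{equation}
Hence $\omega_0$ is the only such state, and it is therefore pure. We call it the \emph{vacuum} and denote its GNS representation by $\pi_0$. A \emph{finite energy sector} is the equivalence class of an irreducible representation $\pi$ with a non-zero vector which is annihilated by $\pi(h_p)$ for all but finitely many $p$.

Set $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$, $C_n=\Lambda_n\setminus\Lambda_{n-1}$ and
$$
H_n=\sum_{p\subseteq\Lambda_n}h_p .
$$
Note that a plaquette is contained in $\Lambda_n$ if and only if it meets $\Lambda_{n-1}$. By a) there is a one-parameter group $\alpha$ on $\A$ such that $\alpha_t(b)=e^{itH_n}be^{-itH_n}$ when $b\in\A_{\Lambda_{n-1}}$. It preserves the local elements, so they form a core for its generator, \cite[Corollary 3.1.7]{BR}. A state $\omega$ is therefore a \emph{ground state} exactly when
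\begin{equation}\label{gs}
\omega(b^*[H_n,b])\geq 0,\qquad b\in\A_{\Lambda_{n-1}},\ n\geq 1 .
\end{equation}

The next two lemmas are standard in the theory of quantum codes, cf. \cite{BPT}. We include the proofs.

\begin{lemma}\label{union}
Let $R_1,\dots,R_k$ be rectangles whose mutual distances exceed $s$, and set $P=\prod_jP_{R_j^s}$. If $b$ is supported in $\bigcup_jR_j$ and $b'$ is supported outside $\bigcup_jR_j^s$, then
$$
Pbb'P=\omega_0(b)Pb'P .
$$
\end{lemma}
\begin{proof}
We may assume that $b=b_1\cdots b_k$ with $b_j\in\A_{R_j}$. The projection $P_{R_j^s}$ dominates $P$, and it commutes with $b'$ and with $b_i$ for $i\neq j$. Using \eqref{lto} once for each $j$ we get $Pbb'P=\prod_j\omega_0(b_j)\,Pb'P$. Take $b'=1$ and apply $\omega_0$ to see that the scalar is $\omega_0(b)$.
\end{proof}

\begin{lemma}\label{code}
Let $Q$ be a projection on a finite dimensional Hilbert space $\mathcal H_1\otimes\mathcal H_2\otimes\mathcal H_3$. Assume that $QbQ\in\mathbb CQ$ whenever $b$ acts on $\mathcal H_1$ alone or on $\mathcal H_2$ alone. Then the rank of $Q$ is at most $\dim\mathcal H_3$.
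\end{lemma}
\begin{proof}
Let $\xi_1,\dots,\xi_k$ be an orthonormal basis for the range of $Q$, and consider the pure state given by $k^{-1/2}\sum_i\xi_i\otimes e_i$, where the $e_i$ form the standard basis of a fourth factor $\mathbb C^k$. Let $S$ denote the von Neumann entropy of its marginals. By assumption the marginal on the factors $1$ and $4$ is a product state. Hence
$$
S_1+\log k=S_{14}=S_{23}\leq S_2+S_3 .
$$
Similarly $S_2+\log k\leq S_1+S_3$. Adding the two inequalities gives $\log k\leq S_3\leq\log\dim\mathcal H_3$.
\end{proof}

\section{The graph of a commuting Hamiltonian}\label{graph}

Condition c) is not used in this section. Set $\B_0=\mathbb C1$ and
$$
\B_n=\left\{b\in\A_{\Lambda_n}:\ [b,h_p]=0\ \text{ when }\ p\not\subseteq\Lambda_n\right\},\qquad n\geq 1 .
$$
Then $\A_{\Lambda_{n-1}}\subseteq\B_n\subseteq\A_{\Lambda_n}$. In particular, the centre of $\B_n$ is contained in $\A_{C_n}$. The construction which follows depends only on these properties:
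\begin{enumerate}
\item[1)] The $\B_n$ are finite dimensional $C^*$-algebras which increase to the algebra of local elements, and $\B_0=\mathbb C1$.
\item[2)] The $H_n$ are sums over increasing finite sets of terms which exhaust the Hamiltonian, $H_0=0$, and $H_n\in\B_n$.
\item[3)] The terms which do not occur in $H_n$ commute with $\B_n$.
\end{enumerate}

Let $V_n$ be the set of minimal central projections in $\B_n$, and let $L_w$ be the Hilbert space of the irreducible representation of $\B_n$ corresponding to $w\in V_n$. As a representation of $\B_{n-1}$ it decomposes as
$$
L_w=\bigoplus_{v\in V_{n-1}}L_v\otimes M_{v,w}.
$$
The positive element $H_n-H_{n-1}\in\B_n$ commutes with $\B_{n-1}$, so it acts on the multiplicity spaces $M_{v,w}$. Choose an orthonormal basis of eigenvectors in each of them. We define a directed graph $G$ with vertex set $\bigsqcup_nV_n$ by drawing an edge $e$ from $v$ to $w$ for each basis vector in $M_{v,w}$, and we let $F(e)\geq 0$ be the eigenvalue. By b), either $F(e)=0$ or $F(e)\geq 1$. Every vertex emits at least one and at most finitely many edges.

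All paths will start at the single vertex in $V_0$. The \emph{energy} $F(\mu)$ of a finite or infinite path $\mu$ is the sum of $F$ over its edges. By induction, $L_w$ has an orthonormal basis indexed by the paths which end at $w$. Thus $\B_n$ is spanned by matrix units $E_{\mu,\nu}$, where $\mu$ and $\nu$ are paths of length $n$ with the same endpoint, and
\begin{equation}\label{units}
E_{\mu,\nu}=\sum_eE_{\mu e,\nu e},\qquad H_n=\sum_{|\mu|=n}F(\mu)E_{\mu,\mu}.
\end{equation}
It follows that $\alpha_t(E_{\mu,\nu})=e^{it(F(\mu)-F(\nu))}E_{\mu,\nu}$. In other words, $\A$ is the corner of the graph $C^*$-algebra $C^*(G)$ given by the initial vertex, and $\alpha$ is the generalised gauge action defined by $F$.

Let $\Omega$ be the compact space of infinite paths $x=x_1x_2\cdots$, and write $x|n=x_1\cdots x_n$. A state $\omega$ defines a Borel probability measure $m_\omega$ on $\Omega$ which gives mass $\omega(E_{\mu,\mu})$ to the set of paths beginning with $\mu$. By \eqref{units},
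\begin{equation}\label{mean}
\omega(H_n-H_m)=\int_\Omega\sum_{m<i\leq n}F(x_i)\ dm_\omega(x).
\end{equation}
A path $x\in\Omega$ is a \emph{geodesic} when, for every $n$, the path $x|n$ has minimal energy among the paths with the same endpoint. Let $\Geo$ be the set of geodesics. The next lemma is Theorem 5.3 of \cite{Th1} in the form we need.

\begin{lemma}\label{geo}
A state $\omega$ is a ground state if and only if $m_\omega(\Geo)=1$.
\end{lemma}
\begin{proof}
By 1) and 3), $\omega$ is a ground state if and only if $\omega(b^*[H_n,b])\geq 0$ for all $n$ and all $b\in\B_n$. For $b=E_{\nu,\mu}$ this reads
$$
(F(\nu)-F(\mu))\,\omega(E_{\mu,\mu})\geq 0 .
$$
So a ground state gives mass zero to the paths beginning with a non-minimal $\mu$.

Conversely, assume that $m_\omega(\Geo)=1$. Set $H_n'=H_n-\sum_{w\in V_n}\lambda_ww$, where $\lambda_w$ is the least energy of a path ending at $w$. Then $H_n'\geq 0$ and $\omega(H_n')=0$. Hence
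$$
\omega(b^*[H_n,b])=\omega(b^*[H_n',b])=\omega(b^*H_n'b)\geq 0
$$
for $b\in\B_n$.
\end{proof}

Two paths $x,y\in\Omega$ are \emph{tail equivalent} when $x_i=y_i$ for all large $i$. Each tail class $a$ is countable and carries a representation $\pi_a$ of $\A$ on $\ell^2(a)$, in which $E_{\mu,\nu}$ replaces an initial segment $\nu$ by $\mu$ and annihilates the other basis vectors. The projections $\pi_a(E_{x|n,x|n})$ decrease to the projection onto $\mathbb C\delta_x$ when $x\in a$, and to $0$ when $x\notin a$. It follows that the $\pi_a$ are irreducible and mutually inequivalent. Let $\omega_x$ be the vector state of $\delta_x$. Its measure is the Dirac measure at $x$.

Set
$$
Y_m=\{x\in\Omega:\ F(x_i)=0\ \text{ for all }\ i>m\},\qquad Y=\bigcup_mY_m .
$$
Then $Y$ is the set of paths of finite energy, and it is a union of tail classes.

\begin{lemma}\label{atomic}
Assume that $Y$ is countable. Let $\pi$ be a representation of $\A$ and $\xi$ a unit vector whose state $\omega$ satisfies $m_\omega(Y)=1$. Then $\xi$ lies in a subrepresentation which is a direct sum of copies of the $\pi_a$, $a\subseteq Y$. The finite energy sectors are exactly the classes of these $\pi_a$.
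\end{lemma}
\begin{proof}
Let $q_x$ be the strong limit of $\pi(E_{x|n,x|n})$. These projections are mutually orthogonal and $\|q_x\xi\|^2=m_\omega(\{x\})$, so $\xi=\sum_{x\in Y}q_x\xi$. The identity $q_x\pi(b)q_x=\omega_x(b)q_x$ holds for matrix units and hence for all $b\in\A$. Every non-zero $q_x\xi$ generates therefore a copy of $\pi_a$, where $a$ is the class of $x$. The closed span of these irreducible subrepresentations is a direct sum of copies of them, and it contains $\xi$.

By \eqref{mean}, a state $\omega$ vanishes on $h_p$ for all $p\not\subseteq\Lambda_m$ if and only if $m_\omega(Y_m)=1$. This gives the last statement.
\end{proof}

\section{The energy of a geodesic}\label{energy}

For $n>s$, let $T_n$ be the set of plaquettes which are contained in $\Lambda_{n+s}$ but not in $\Lambda_{n-s}$. The point of this section is that a state with few excitations in $T_n$ looks like the vacuum on nearly all of $C_n$, so that the inside of $C_n$ can be replaced by the vacuum at small cost.

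\begin{lemma}\label{contour}
Let $n>s$ and $S\subseteq T_n$. There is a set $Z\subseteq C_n$ with
$$
|Z|\leq 4s+(2s+2)^2|S|
$$
such that every state which vanishes on $h_p$ for all $p\in T_n\setminus S$ agrees with $\omega_0$ on $\A_{C_n\setminus Z}$.
\end{lemma}
\begin{proof}
First remove from $C_n$ the $4s$ sites $(i,\pm n)$ with $n-s\leq|i|\leq n-1$. This leaves four straight segments whose mutual distances exceed $s$. Then remove all sites which lie in $p^s$ for some $p\in S$, and let $Z$ be the set of all removed sites. Since $p^s$ is a square with $2s+2$ sites on each side, $|Z|$ obeys the stated bound, and $C_n\setminus Z$ is a union of straight segments $R_1,\dots,R_k$ whose mutual distances still exceed $s$.

A plaquette contained in $R_j^s$ lies in $\Lambda_{n+s}$ and misses $\Lambda_{n-s-1}$, so it belongs to $T_n$. By construction it does not belong to $S$. A state as in the lemma takes therefore the value $1$ on $\prod_jP_{R_j^s}$, and Lemma \ref{union} applies with $b'=1$.
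\end{proof}

\begin{lemma}\label{fill}
Let $S$ and $Z$ be as in Lemma \ref{contour}, and let $\omega$ be a ground state which vanishes on $h_p$ for all $p\in T_n\setminus S$. Then $\omega(H_n)\leq 4J|Z|$.
\end{lemma}
\begin{proof}
Call a plaquette which misses $Z$ \emph{inner} if it is contained in $\Lambda_n$, and \emph{outer} otherwise. Let $\mathcal C$ be the $C^*$-algebra of elements in $\A_{\Lambda_n\setminus Z}$ which commute with $h_p$ for all outer $p$. It contains $\A_{\Lambda_{n-1}}$, so its centre lies in $\A_{C_n\setminus Z}$. By a) it also contains $P=P_{\Lambda_n\setminus Z}$. Let $z$ be the central support of $P$ in $\mathcal C$. Lemma \ref{contour} gives
$$
\omega(z)=\omega_0(z)\geq\omega_0(P)=1 .
$$

In each simple summand of $z\mathcal C$, choose matrix units whose first diagonal projection lies under $P$. Their first rows form a finite family $u_i\in\mathcal C$ with $Pu_i=u_i$ and $\sum_iu_i^*u_i=z$. By \eqref{gs},
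$$
0\leq\sum_i\omega(u_i^*[H_{n+1},u_i])=\sum_{p\subseteq\Lambda_{n+1}}\Big(\sum_i\omega(u_i^*h_pu_i)-\omega(h_p)\Big),
$$
where we used that $\omega(zh_p)=\omega(h_p)$. An outer plaquette contributes $0$, because $h_p$ commutes with the $u_i$. An inner plaquette contributes $-\omega(h_p)$, because $h_pP=0$. A plaquette which meets $Z$ contributes at most $J-\omega(h_p)$, and there are at most $4|Z|$ of them. Every plaquette in $\Lambda_n$ is of one of the last two kinds, so $0\leq 4J|Z|-\omega(H_n)$.
\end{proof}

\begin{prop}\label{bounded}
Set $c=16J(s+1)^2$. Then $\omega(H_n)\leq c$ for every ground state $\omega$ and every $n$. Every geodesic has energy at most $c$, and in particular $\Geo\subseteq Y$.
\end{prop}
\begin{proof}
Let $n>s$. For $S\subseteq T_n$, let $\Pi_S$ be the joint spectral projection on which $h_p\neq 0$ for $p\in S$ and $h_p=0$ for $p\in T_n\setminus S$. These projections have sum $1$ and commute with every $h_p$. When $\omega(\Pi_S)>0$, the state $\omega(\Pi_S\,\cdot\,\Pi_S)/\omega(\Pi_S)$ is a ground state, as is seen by applying \eqref{gs} to $b\Pi_S$. It satisfies the assumption of Lemma \ref{fill}, and hence
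$$
\omega(\Pi_SH_n\Pi_S)\leq c\,(1+|S|)\,\omega(\Pi_S).
$$
By b), $\sum_S|S|\,\Pi_S\leq H_{n+s}-H_{n-s}$. Set $f(n)=\omega(H_n)$ and sum over $S$ to get
$$
f(n-s)\leq f(n)\leq c\,\big(1+f(n+s)-f(n-s)\big).
$$
With $k=n-s$ this implies that
$$
f(k+2s)-c\ \geq\ (1+c^{-1})\,(f(k)-c),\qquad k\geq 1 .
$$
If $f(k)>c$ for some $k$, then $f$ grows exponentially. This is impossible since $f(n)\leq 4Jn^2$.

Finally, when $x$ is a geodesic, $\omega_x$ is a ground state by Lemma \ref{geo}, and $\omega_x(H_n)=F(x|n)$.
\end{proof}

\section{The ground states}\label{exits}

It remains to describe $Y$. We first bound the number of vertices available to its paths at a given level, and then the number of ways to reach them.

\begin{lemma}\label{vertices}
Let $n>m+s$. The paths in $Y_m$ pass through at most $d^{8s}$ vertices of $V_n$.
\end{lemma}
\begin{proof}
Take $Z$ from Lemma \ref{contour} with $S=\emptyset$, and set $D=\dim\mathcal H_Z\leq d^{4s}$. Let $\sigma$ be the state on $\A_{C_n}=\A_{C_n\setminus Z}\otimes\A_Z$ which is the product of $\omega_0$ and the normalised trace.

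Suppose that $x\in Y_m$ passes through $w\in V_n$. Then $\omega_x$ vanishes on $h_p$ for $p\in T_n$, so it agrees with $\omega_0$ on $\A_{C_n\setminus Z}$. The average of $\omega_x|_{\A_{C_n}}$ over conjugation by the $D^2$ Weyl unitaries of $\A_Z\simeq M_D(\mathbb C)$ is therefore $\sigma$. One of these unitaries is $1$, and hence $\omega_x\leq D^2\sigma$ on $\A_{C_n}$. Now $w\in\A_{C_n}$ and $\omega_x(w)=1$, so $\sigma(w)\geq D^{-2}$. The projections in $V_n$ are mutually orthogonal, and at most $D^2$ of them can have this property.
\end{proof}

\begin{lemma}\label{finite}
$Y_m$ is finite for every $m$.
\end{lemma}
\begin{proof}
Let $n>m+4s$. Fix $y\in Y_m$, and let $M$ be the set of paths $x|n$, $x\in Y_m$, which have the same endpoint as $y|n$. We show that
\begin{equation}\label{M}
|M|\leq d^{(2m+8s+1)^2}.
\end{equation}
Together with Lemma \ref{vertices} this bounds $\#\{x|n:x\in Y_m\}$ independently of $n$, which proves the lemma.

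Choose a unit vector $\xi\in\mathcal H_{\Lambda_{n+s}}$ in the range of $E_{y|(n+s),\,y|(n+s)}$, and set $\xi_\mu=E_{\mu,y|n}\xi$ for $\mu\in M$. These vectors are orthonormal. Let $Q$ be the projection onto their span. The vector $\xi_\mu$ lies under the diagonal projection of the path $\mu y_{n+1}\cdots y_{n+s}$, so it is annihilated by $H_{n+s}-H_m$. Thus
\begin{equation}\label{Q1}
h_pQ=0\quad\text{when }\ p\subseteq\Lambda_{n+s}\setminus\Lambda_m .
\end{equation}
Set $O=\Lambda_{n+s}\setminus\Lambda_n$. An element $b'\in\A_O$ commutes with $\B_n$, and hence
\begin{equation}\label{Q2}
Qb'Q=\langle b'\xi,\xi\rangle Q .
\end{equation}

Consider the following sets of integers:
\begin{align*}
I&=\{i:\ m+s<|i|\leq n-s\},\\
I'&=\{i:\ m+2s<|i|\leq n-2s\},\\
I''&=\{i:\ |i|\leq n\}\setminus I .
\end{align*}
The first two consist of two intervals each and the last of three. The distance between $I'$ and $I''$ is $s+1$. Set
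$$
X_1=I\times I,\qquad X_2=(I'\times I'')\cup(I''\times I'),\qquad X_3=\Lambda_n\setminus(X_1\cup X_2).
$$
Each of $X_1$ and $X_2$ is a union of rectangles whose mutual distances exceed $s$, and
$$
X_1^s\subseteq\Lambda_n\setminus\Lambda_m,\qquad X_2^s\subseteq\Lambda_{n+s}\setminus\Lambda_m .
$$
It follows from Lemma \ref{union}, \eqref{Q1} and \eqref{Q2} that $QbQ\in\mathbb CQ$ both for $b\in\A_{X_1\cup O}$ and for $b\in\A_{X_2}$. Lemma \ref{code} gives $|M|\leq d^{|X_3|}$. Neither coordinate of a site in $X_3$ belongs to $I'$, so $|X_3|\leq(2m+8s+1)^2$. This is \eqref{M}.
\end{proof}

\begin{lemma}\label{classes}
$Y$ consists of at most $d^{8s}$ tail classes.
\end{lemma}
\begin{proof}
Finitely many mutually inequivalent paths in $Y$ lie in a common $Y_m$. By Lemma \ref{finite} there is an $n>m+s$ such that the elements of $Y_m$ are determined by their first $n$ edges. Suppose that $x,y\in Y_m$ pass through the same vertex of $V_n$. Then $x_1\cdots x_ny_{n+1}y_{n+2}\cdots$ belongs to $Y_m$ and must be equal to $x$. So $x$ and $y$ are tail equivalent. Inequivalent paths in $Y_m$ pass therefore through distinct vertices of $V_n$, and Lemma \ref{vertices} applies.
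\end{proof}

Let $\mathcal S$ be the set of tail classes in $Y$. For $a\in\mathcal S$, the total Hamiltonian $H_a=\sum_p\pi_a(h_p)$ is the self-adjoint diagonal operator on $\ell^2(a)$ given by $H_a\delta_x=F(x)\delta_x$. Its eigenvalues are finite sums of numbers from the finite set in b), so a bounded interval contains only finitely many of them. There is therefore a least eigenvalue $\lambda_a$, and it is isolated in the spectrum. Let $K_a$ be the corresponding eigenspace.

\begin{thm}\label{main}
Assume a), b) and c). There are at most $d^{8s}$ finite energy sectors, and they are represented by the mutually inequivalent representations $\pi_a$, $a\in\mathcal S$. Their least energies satisfy $\lambda_a\leq 16J(s+1)^2$. The formula
\begin{equation}\label{formula}
\omega(b)=\sum_{a\in\mathcal S}\Tr\big(\rho_a\pi_a(b)\big),\qquad b\in\A,
\end{equation}
defines an affine bijection from the set of families of positive operators $\rho_a$ on $K_a$ with $\sum_a\Tr\rho_a=1$ onto the set of all ground states.
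\end{thm}
\begin{proof}
The first statement follows from Lemma \ref{classes} and Lemma \ref{atomic}. A path of finite energy is a geodesic if and only if no change of an initial segment lowers its energy, that is, if and only if it has the least energy in its tail class. Hence $K_a=\ell^2(\Geo\cap a)$, and the bound on $\lambda_a$ follows from Proposition \ref{bounded}.

Let $\omega$ be a ground state. By Lemma \ref{geo} and Proposition \ref{bounded}, $m_\omega(Y)=1$. By Lemma \ref{atomic}, $\omega$ is normal with respect to $\bigoplus_a\pi_a$. This representation generates the von Neumann algebra $\bigoplus_aB(\ell^2(a))$, so $\omega$ has the form \eqref{formula} for unique positive trace class operators $\rho_a$ on $\ell^2(a)$.

For any state of this form, $m_\omega(\{x\})=\langle\rho_a\delta_x,\delta_x\rangle$ when $x\in a$. By Lemma \ref{geo} it is therefore a ground state if and only if each $\rho_a$ is supported on $K_a$.
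\end{proof}

In particular, every ground state generates a finite direct sum of type $I$ factors. The pure ground states are the vector states of unit vectors in the $K_a$, and two of them are equivalent exactly when they come from the same $a$.

\section{Anyons}\label{anyons}

A \emph{cone} is the set of sites in an open sector of the plane with arbitrary apex and with opening angle strictly between $0$ and $2\pi$. A representation $\pi$ of $\A$ satisfies the \emph{superselection criterion} when, for every cone $\Delta$, the restrictions of $\pi$ and $\pi_0$ to $\A_{\mathbb Z^2\setminus\Delta}$ are unitarily equivalent, cf. \cite{Na}. The equivalence classes of irreducible representations with this property are the \emph{anyon sectors}.

\begin{prop}\label{dhr}
A representation which satisfies the superselection criterion is a direct sum of copies of the $\pi_a$, $a\in\mathcal S$. In particular, there are at most $d^{8s}$ anyon sectors.
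\end{prop}
\begin{proof}
Let $P_{m,n}$ be the projection onto the kernel of $H_n-H_m$. For any state $\varphi$ we have $m_\varphi(Y_m)=\inf_n\varphi(P_{m,n})$. This tends to $1$ as $m\to\infty$ when $\varphi$ is a vector state of $\pi_0$, because $\pi_0$ is equivalent to one of the $\pi_a$.

Choose two cones $\Delta_1,\Delta_2$ so far apart that no plaquette meets both. Let $P^j_{m,n}$ be the projection onto the common kernel of those terms of $H_n-H_m$ whose plaquettes miss $\Delta_j$. Then $P_{m,n}=P^1_{m,n}P^2_{m,n}$. Let $\omega$ be a vector state of the given representation. Outside $\Delta_j$ it agrees with a vector state $\varphi_j$ of $\pi_0$, and hence
$$
\omega(1-P_{m,n})\leq\sum_{j=1}^2\varphi_j(1-P^j_{m,n})\leq\sum_{j=1}^2\big(1-m_{\varphi_j}(Y_m)\big).
$$
It follows that $m_\omega(Y)=1$. Lemma \ref{atomic} applies therefore to every unit vector.
\end{proof}

We say that the Hamiltonian is \emph{translation invariant} when all sites carry the same Hilbert space and the translation automorphisms $\tau_t$, $t\in\mathbb Z^2$, satisfy $\tau_t(h_p)=h_{p+t}$. Then $\omega_0$ is translation invariant, and $\mathbb Z^2$ acts on the set of finite energy sectors. Since this set is finite, there is an integer $k\geq 1$ such that $k\mathbb Z^2$ acts trivially.

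\begin{lemma}\label{move}
Assume that the Hamiltonian is translation invariant. Let $\omega$ be a pure state which vanishes on all but finitely many $h_p$, and let $t\in k\mathbb Z^2\setminus\{0\}$. There is an $n$ and a unitary $u\in\A_{\Lambda_n}$ such that
$$
\omega\circ\tau_{-t}=\omega(u^*\,\cdot\,u).
$$
Furthermore, $\omega$ agrees with $\omega_0$ outside the strip $\bigcup_{j\geq 0}(\Lambda_n+jt)$.
\end{lemma}
\begin{proof}
The states $\omega$ and $\omega\circ\tau_{-t}$ are vector states of the same $\pi_a$, and by \eqref{mean} both vectors lie in $\ell^2(a\cap Y_m)$ for some $m$. By Lemma \ref{finite}, $a\cap Y_m$ is a finite set of tail equivalent paths, so there is an $n$ such that they all agree after the $n$'th edge. The algebra $\B_n$ acts as a full matrix algebra on the span of the paths with this tail. It contains therefore a unitary $u$ which takes the first vector to the second.

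Let $b$ be local and supported outside the strip. Then $\tau_{-jt}(b)$ commutes with $u$ for all $j\geq 0$, and hence
$$
\omega\big(\tau_{-(j+1)t}(b)\big)=\omega\big(u^*\tau_{-jt}(b)u\big)=\omega\big(\tau_{-jt}(b)\big).
$$
For large $j$ it follows from \eqref{lto} that $\omega(\tau_{-jt}(b))=\omega_0(\tau_{-jt}(b))=\omega_0(b)$. Thus $\omega(b)=\omega_0(b)$.
\end{proof}

\begin{thm}\label{same}
Assume a), b) and c), and that the Hamiltonian is translation invariant. For an irreducible representation $\pi$ of $\A$ the following are equivalent.
\begin{enumerate}
\item[i)] $\pi$ is the GNS representation of a pure ground state.
\item[ii)] $\pi$ belongs to a finite energy sector.
\item[iii)] $\pi$ satisfies the superselection criterion.
\end{enumerate}
\end{thm}
\begin{proof}
Theorem \ref{main} shows that i) and ii) are equivalent, and Proposition \ref{dhr} that iii) implies ii). It remains to show that $\pi_a$ satisfies the criterion. We use that two factor states of an infinite spin algebra are quasi-equivalent if and only if the norm of their difference, restricted to the complement of a finite set, tends to zero as the set increases, \cite[Corollary 2.6.11]{BR}.

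Let $\Delta$ be a cone with complement $\Delta^c$, and let $x\in a$. Choose $t\in k\mathbb Z^2\setminus\{0\}$ whose direction is interior to the cone. All but finitely many sites of the strip in Lemma \ref{move} lie in $\Delta$, so $\omega_x$ and $\omega_0$ agree on the complement of a finite set in $\Delta^c$. Since $\A=\A_\Delta\otimes\A_{\Delta^c}$, an irreducible representation of $\A$ restricts to a factor representation of each tensor factor. It follows that the restrictions of $\pi_a$ and $\pi_0$ to $\A_{\Delta^c}$ are quasi-equivalent.

We claim that the factor $\pi_a(\A_{\Delta^c})'$ is infinite. If it were finite, its trace would restrict to a normal state on $\pi_a(\A_\Delta)''$, and $\omega_x$ would be quasi-equivalent on $\A_\Delta$ to the trace state $\tr$. For a local element $b$ this would give
$$
\omega_0(b)=\lim_{j\to\infty}\omega_x(\tau_{jt}(b))=\tr(b),
$$
which is impossible since $\omega_0$ is pure. The claim holds for every $a\in\mathcal S$, and thus also for $\pi_0$. Each of the two restrictions to $\A_{\Delta^c}$ is therefore unitarily equivalent to its own countably infinite multiple. As they are quasi-equivalent and act on separable spaces, they are unitarily equivalent.
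\end{proof}

\begin{remark}
In the translation invariant case, $K_a$ is infinite dimensional unless $a$ is the sector of the vacuum. Indeed, if $\Geo\cap a$ is finite, all ground states of the sector vanish on $h_p$ outside a fixed square. The set of these states is invariant under $k\mathbb Z^2$, so they vanish on every $h_p$.

It follows, as in Remark 5.5 of \cite{Th1}, that only $\omega_0$ can be a limit of $\beta$-KMS states as $\beta\to\infty$. Such a limit is a ground state, and by the KMS condition it takes the same value on $E_{\mu,\mu}$ and $E_{\nu,\nu}$ when $\mu$ and $\nu$ have the same endpoint and energy. Its measure gives therefore the same mass to all points of $\Geo\cap a$, and this mass is zero when the set is infinite.
\end{remark}

\begin{example}\label{kitaev}
Let $\Gamma$ be any finite group. In Kitaev's model each edge of the square lattice is oriented and carries $\ell^2(\Gamma)$. The gauge transformation by $g\in\Gamma$ at a vertex $v$ multiplies the labels of outgoing edges by $g$ from the left and those of incoming edges by $g^{-1}$ from the right. Let $A_v$ be the average of these unitaries, and let $B_f$ be the projection onto the labellings with trivial holonomy around the face $f$. The Hamiltonian is
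$$
\sum_v(1-A_v)+\sum_f(1-B_f).
$$
Its terms are commuting projections which satisfy (LTO1), \cite{CDH}, \cite{CHK}, so Theorems \ref{main} and \ref{same} apply.

To identify the sectors we use a graph adapted to the model. For $n\geq 1$, let $H_n$ consist of the terms from the faces and the interior vertices of the square $[-n,n]^2$. Let $\B_n$ consist of the operators on the edges of the square which commute with all functions of the boundary labels and with the gauge transformations at the boundary vertices, restricted to the square. Conditions 1)--3) of Section \ref{graph} hold.

For a labelling $\gamma$ of the boundary edges, let $W_\gamma$ be the space of functions on the labellings of the square which extend $\gamma$. The gauge orbit of $\gamma$ is determined by the conjugacy class of its holonomy $g$ from a base vertex, and evaluation at the base vertex identifies the stabiliser of $\gamma$ with the centraliser $\Gamma_g$. The irreducible representations of $\B_n$ are therefore the non-zero spaces
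$$
L_{g,\chi}=\Hom_{\Gamma_g}(\chi,W_\gamma),
$$
where $\chi$ is an irreducible representation of $\Gamma_g$ and the pair $(g,\chi)$ is taken up to conjugacy. All of them are non-zero, since the stabiliser acts freely on the labellings of the interior edges.

Next we find the edges of the graph with $F=0$. Fix a boundary labelling $\gamma'$ of the square of level $n+1$. Consider its extensions to the ring between the two squares, including the inner boundary, which have trivial holonomy on all faces of the ring. The gauge group of the inner boundary acts freely and transitively on them. Indeed, one edge leading outwards from each inner boundary vertex can be given the label $1$ in exactly one way, and the faces of the ring then determine the remaining labels. Let $\gamma$ be the inner boundary labelling of this normalised extension.

Restriction to the normalised extension is a $\B_n$-linear bijection from the kernel of $H_{n+1}-H_n$ in $W_{\gamma'}$ onto $W_\gamma$. Take the two ends of a normalised edge as base vertices. Then $\gamma$ and $\gamma'$ have the same holonomy $g$, and the bijection intertwines the two actions of $\Gamma_g$. So exactly one edge with $F=0$ ends at the vertex $(g,\chi)$ of level $n+1$, and it comes from the vertex $(g,\chi)$ of level $n$. By Lemma \ref{atomic}, the finite energy sectors are indexed by the conjugacy classes of pairs $(g,\chi)$, that is, by the irreducible representations of the quantum double $D(\Gamma)$.

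The spaces $K_a$ can also be read off. Choose a spanning tree of the square which contains all but one of the boundary edges. A labelling which extends $\gamma$ is described by its holonomies $t_v$ along the tree from the base vertex to the interior vertices, together with its holonomies $g_f$ along based loops around the faces. The loops can be chosen and ordered so that the only constraint is $\prod_fg_f=g$. The group $\Gamma_g$ acts on the $t_v$ by left multiplication and on the $g_f$ by conjugation. The projection $A_v$ averages over $t_v$, and $B_f$ requires that $g_f=1$.

If no term is violated, then $g=1$ and the representation of $\Gamma_g$ is trivial. If exactly one vertex term is violated, then $g=1$ and the representation is $\ell^2(\Gamma)\ominus\mathbb C$. If exactly one face term is violated, then $g$ is any element other than $1$ and the representation is trivial. One violated term of each kind gives any $g\neq 1$ with the restriction of $\ell^2(\Gamma)\ominus\mathbb C$ to $\Gamma_g$, which contains every non-trivial $\chi$. Hence
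$$
\lambda_{(g,\chi)}=\begin{cases}0&\text{when $g$ and $\chi$ are both trivial,}\\ 1&\text{when exactly one of them is trivial,}\\ 2&\text{when neither is trivial.}\end{cases}
$$
The ground states of the model are thus exactly the states \eqref{formula}, where $a$ runs through the irreducible representations of $D(\Gamma)$ and $K_a$ consists of the vectors in that sector with $\lambda_a$ violated terms. For abelian $\Gamma$ this recovers the classification in \cite{CNN}.
\end{example}

\begin{example}
The Levin--Wen model of a unitary fusion category $\mathcal F$ is a translation invariant model of commuting projections which satisfies (LTO1), \cite{QW}, \cite{JNPW}. By \cite{BoK} its anyon sectors are in bijection with the isomorphism classes of simple objects in the Drinfeld centre of $\mathcal F$. It follows from Theorems \ref{main} and \ref{same} that all its ground states are given by \eqref{formula}, with one summand for each such class.
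\end{example}

\begin{example}
Theorem \ref{main} is special to the plane. Place a copy of the model from Example \ref{kitaev}, with $\Gamma$ non-trivial, in each horizontal layer of $\mathbb Z^3$. The three-dimensional versions of a), b) and c) hold. Fix $0<\lambda<1$, and choose in each layer a ground state in a non-trivial sector whose density operator has the non-zero eigenvalues $1/(1+\lambda)$ and $\lambda/(1+\lambda)$. The product of these states is a ground state with infinitely many excitations. The corner of its factor cut out by the support of the state is the Powers factor of type $III_\lambda$.
\end{example}

\end{document}
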